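\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\floatstyle{boxed}
\newfloat{Protocol}{H}{pro}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\e}{\mathbf{e}}

\title{Multi-Party Distributed Point Functions\\ Below the Square-Root Barrier}
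\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that one-way functions suffice for multi-party distributed point functions whose keys are polynomially shorter than the square root of the domain size.

The task is the following:
\begin{itemize}
    \item A dealer holds a vector in $\bits^N$ of weight at most one, and gives a short key to each of $p$ parties.
    \item Each party expands its key, on its own, into an XOR-share of the vector.
    \item Any $p-1$ keys together hide the vector.
\end{itemize}
For $p\ge3$, the best known dependence on $N$ from one-way functions has been $\sqrt N$ since the work of Boyle, Gilboa and Ishai \cite{BGI15}. For all constants $p$ and $\varepsilon>0$, we obtain keys of $O(\lambda N^{\frac{p-1}{2p-1}+\varepsilon})$ bits, where $\lambda$ is the security parameter, with algorithms that run in time $\poly(\lambda,N)$. For three parties the exponent is $2/5+\varepsilon$.

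The main tool is a compiler from linear private information retrieval to distributed point functions. It hides the queries among decoys that cancel, and it uses punctured pseudorandom functions to let the parties apply the client's secret reconstruction coefficients.

The exponent remains below $1/2$ when evaluation at a point is limited to time $N^\tau\poly(\lambda)$, for any constant $\tau>0$. For three parties we also obtain keys of $O(\lambda N^\varepsilon)$ bits, with quasi-polynomial evaluation time, from quasi-polynomially secure pseudorandom generators.
\end{abstract}

\newpage

\section{Introduction}

This paper is about the following secret sharing problem, posed for two parties in \cite{GI14} and for any number of parties in \cite{BGI15}.
\begin{itemize}
    \item A dealer holds a position $\alpha\in[N]$ and a bit $\beta$, and gives one key to each of $p$ parties.
    \item Without interaction, each party expands its key into $N$ bits. The XOR of the $p$ strings must be $\beta$ at position $\alpha$ and $0$ everywhere else.
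    \item Any $t$ keys together must hide $\alpha$ and $\beta$ from a computationally bounded observer.
\end{itemize}
A solution is called a $(p,t)$ \emph{distributed point function}, or $(p,t)$-DPF, and its cost is the length of a key. DPFs let a client read from or write to a database held by $p$ servers without revealing the address \cite{GI14,CBM15}, and the key is what the client uploads. The strongest threshold is $t=p-1$, where a single honest server protects the client. At this threshold one-way functions are necessary for short keys \cite{GI14,BGIK22a}, so one would like to know how far they suffice.

For two parties, one-way functions give keys of $O(\lambda\log N)$ bits, where $\lambda$ is the seed length of a pseudorandom generator \cite{BGI15,BGI16}. For three or more parties and $t=p-1$, the same assumption was only known to give keys that grow like $\sqrt N$ \cite{BGI15}. Whether the exponent $1/2$ can be lowered has been open since then, even for $p=3$.

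\subsection{Our Result}

We lower the exponent for every constant number of parties. We do so by compiling information-theoretic private information retrieval (PIR) \cite{CGKS98} into DPFs. The schemes that the compiler accepts have the following form.

\begin{definition}[Linear PIR]\label{def:pir}
Let $X$ be a finite set and $\F$ a finite field. A \emph{$t$-private $p$-server linear PIR} for $X$, with query length $\ell$ and answer length $L$, consists of a public map $M:\bits^\ell\times X\to\F^L$ and a sampler. On input $\alpha\in X$, the sampler outputs queries $q_1,\dots,q_p\in\bits^\ell$ and coefficients $c_1,\dots,c_p\in\F^L$ such that:
\begin{itemize}
    \item (Correctness) With probability one, $\sum_{i=1}^p\ip{M(q_i,x),c_i}=\ind{x=\alpha}$ for all $x\in X$.
    \item (Privacy) Any $t$ of the queries are independent and uniform in $\bits^\ell$.
\end{itemize}
\end{definition}

To read entry $\alpha$ of a database $D\in\F^X$, a client sends $q_i$ to server $i$, receives $\sum_xD_xM(q_i,x)$, and combines the answers using the $c_i$. The coefficients stay with the client, and the definition promises nothing about them. In particular, giving $(q_i,c_i)$ to party $i$ does not yield a secure DPF.

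We show that a linear PIR for $X$ over a field of characteristic two gives, for every $n$, a $(p,t)$-DPF on the larger domain $[n]\times X$. For constant $p$ and $|\F|$, its keys have $O(n\lambda\ell+L)$ bits. Evaluation time is proportional to $2^\ell$, so we use a PIR with queries of logarithmic length. This gives our main theorem.

\begin{theorem}[Informal]\label{thm:informal}
Assume that one-way functions exist. For all constants $1\le t<p$ and $\varepsilon>0$, there is a $(p,t)$-DPF on $[N]$ that runs in time $\poly(\lambda,N)$ and has keys of
\[
O\!\left(\lambda\cdot N^{\frac{t}{p+t}+\varepsilon}\right)
\]
bits. For $t=p-1$ and $p=3,4,5$, the fraction $t/(p+t)$ is $2/5$, $3/7$ and $4/9$.
\end{theorem}

We prove two further results about the trade-off with evaluation time. For every constant $0<\tau\le1$, evaluation at a point in time $N^\tau\poly(\lambda)$ is possible with keys of $\lambda N^{1/2-\Omega(\tau)}$ bits (Theorem~\ref{thm:fast}). For three parties, quasi-polynomial time and security allow keys of $O(\lambda N^\varepsilon)$ bits (Theorem~\ref{thm:three}).

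These theorems concern XOR-shares and a constant number of parties. The degree of the polynomial running time in Theorem~\ref{thm:informal} is $2^{O(1/\varepsilon)}$, so the improvement is asymptotic. We do not obtain polylogarithmic keys, and their existence from one-way functions remains open for $p\geq3$ and $t=p-1$.

\subsubsection{Comparison with Previous Results}

Gilboa and Ishai \cite{GI14} gave the first two-party DPF with polylogarithmic keys. Boyle, Gilboa and Ishai \cite{BGI15,BGI16} reduced the length to $O(\lambda\log N)$, and \cite{BGI15} also gave a $(p,p-1)$-DPF with keys of $2^{O(p)}\lambda\sqrt N$ bits. Ten years later, Goel, Wang and Wang \cite{GWW25} made the dependence on $p$ polynomial while keeping the keys sublinear in $N$. To our knowledge, no earlier construction from one-way functions has an exponent below $1/2$ for any $p\ge3$ and $t=p-1$.

\paragraph{Stronger Assumptions}
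Shorter keys are known from structured assumptions. Learning with errors gives multi-party function secret sharing for general circuits \cite{DHRW16}. Krips and Pullonen-Raudvere \cite{KP25} obtain polylogarithmic keys from new algebraic assumptions. Our constructions use only a pseudorandom generator, as a black box.

\paragraph{Honest Majority}
Much more is known when $t<p/2$. Bunn, Kushilevitz and Ostrovsky \cite{BKO22} reach the exponent $1/4$ from one-way functions. Boyle, Gilboa, Ishai and Kolobov \cite{BGIK22a} give information-theoretic DPFs with $N^{o(1)}$-bit keys, for three or four parties and one corruption; see also \cite{DZ26}. A recent preprint \cite{PSM26} gives a perfectly secure $(3,1)$-DPF with keys of $2^{O((\log\log N)^2)}$ bits. These schemes give no guarantee against a dishonest majority. In Section~\ref{sec:three} we turn $(3,1)$-DPFs into $(3,2)$-DPFs, but at a superpolynomial cost in evaluation time. The main theorem takes a different route.

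\subsection{Technical Contribution}

\subsubsection{The square-root construction of \cite{BGI15}}

We first recall the construction that we build on. The domain is arranged in $n$ rows of length $N/n$. Each row has $m=2^{p-1}$ \emph{slots}. A slot contains a seed and a \emph{pattern} $b\in\F_2^p$, and party $i$ receives the seed if $b_i=1$. An ordinary row uses all patterns of even weight, in random order. The row that contains $\alpha$ uses all patterns of odd weight, again in random order. A coalition that misses a party cannot tell the two cases apart.

A party that holds the seed of slot $j$ expands it to the length of a row, adds a public correction word $W_j$, and includes the result in its share. In an ordinary row every such term appears an even number of times and cancels. In the special row every term survives, and the correction words are chosen to make the total equal to the desired row. They reveal nothing, because one seed of that row belongs to the honest party alone.

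The key has about $n\lambda+N/n$ bits. The second term comes from the correction words, which must cancel pseudorandom strings as long as a row.

\subsubsection{Our main construction}

We shorten the correction words by confining each slot to a subspace of dimension $L$. Identify a row with $X$ and give each slot a random PIR query $q$. The slot will contribute a vector of the form $\ip{M(q,\cdot),c}$, so its correction word needs only $L$ symbols. In the special row, the slot held by party $i$ alone receives the real query $q_i$ and is corrected to the coefficient $c_i$. The other slots of that row are corrected to zero. A coalition sees only the real queries of its own members, and these look like all the other queries.

The difficulty is to hide the $c_i$. In \cite{BGI15} all slots contribute to the same space, so one unknown seed masks the whole row. Our slots contribute to different subspaces. Each of them needs a mask of its own, even when corrupted parties hold the slot and know its query.

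We therefore replace the seed of a slot by $m$ pseudorandom functions on the set of all queries, one for each even pattern $a$. At every query other than $q$, function $a$ is evaluated by the parties in the pattern $a$, so it cancels. At $q$ it is evaluated by the parties in the pattern $a+b$. Punctured keys implement this with $O(\lambda\ell)$ bits per function, and only parties with $b_i=1$ need to know $q$. If $b$ is even, the values at $q$ cancel as well. If $b$ is odd, then $a+b$ runs over all odd patterns, so \emph{each} party has a value at $q$ that no other party can compute. The honest party's value is the mask. The table shows the special row for $p=3$, when parties $1$ and $2$ collude.

\begin{center}
\begin{tabular}{l|cccc}
bits $b_1b_2$ seen by the coalition & $00$ & $01$ & $10$ & $11$\\ \hline
full pattern $b$ & $001$ & $010$ & $100$ & $111$\\
query in the slot & $q_3$ (unseen) & $q_2$ & $q_1$ & fresh\\
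coefficient after correction & $c_3$ & $c_2$ & $c_1$ & $0$\\
function $a$ that supplies the mask & $000$ & $011$ & $101$ & $110$
\end{tabular}
\end{center}

The correction words are common to all rows, so $n$ and $L$ add in the key length. Beimel, Ishai and Kushilevitz \cite{BIK05} give a PIR with $\ell=O(\log|X|)$ and $L\approx|X|^{t/p}$. Balancing $n$ against $(N/n)^{t/p}$ gives the exponent $t/(p+t)$.

Several other ingredients have appeared before. A full key and a punctured key are a standard way to share a point function whose location is known to one of two parties \cite{BCG+19,SGRR19}. Enumerating all short queries underlies PIR with preprocessing \cite{BIM04}. Point functions located at the queries of a local decoder are used for privacy amplification in \cite{BGIK22b}. Our contribution is the slot described above, and the compiler that it makes possible.

\section{Preliminary}

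Logarithms are in base two. We write $\e_i$ for a unit vector and $\ind{\cdot}$ for an indicator.

\subsection{Distributed Point Functions}

All distributions are indexed by the security parameter $\lambda$, and adversaries are non-uniform circuits. Let $S=S(\lambda)\ge\lambda$. Two distributions are \emph{$S$-indistinguishable} if, for every constant $c$ and all large $\lambda$, no circuit of size $S^c$ distinguishes them with advantage $S^{-c}$. The choice $S=\lambda$ is the usual notion, and we then omit $S$.

\begin{definition}[DPF]
Let $D$ be a finite set and $\mathbb G$ an abelian group. A \emph{$(p,t)$-DPF} on $D$ with outputs in $\mathbb G$ consists of a randomized algorithm $\Gen(1^\lambda,\alpha,\beta)$, which outputs keys $k_1,\dots,k_p$, and a deterministic algorithm $\Eval$. For all $\alpha,x\in D$ and $\beta\in\mathbb G$, with probability one,
\[
\sum_{i=1}^p\Eval(i,k_i,x)=\ind{x=\alpha}\cdot\beta .
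\]
It is \emph{$S$-secure} if, for every $I\subset[p]$ with $|I|\le t$, there is a distribution that does not depend on $(\alpha,\beta)$ and is $S$-indistinguishable from $(k_i)_{i\in I}$ for every choice of $(\alpha,\beta)$. It is \emph{perfectly secure} if these distributions are equal.
\end{definition}

Evaluation time is measured with random access to the key. If $\F$ has characteristic two, a DPF with outputs in $\F^w$ gives one with outputs in $\F_2^w$. To see this, apply to each output coordinate a fixed $\F_2$-linear map $\F\to\F_2$ that sends $1$ to $1$.

\subsection{Pseudorandomness}

A polynomial-time map $G:\bits^\lambda\to\bits^{2\lambda}$ is an \emph{$S$-secure generator} if its output on a uniform seed is $S$-indistinguishable from uniform.

\begin{fact}[\cite{HILL99}]\label{fact:hill}
If one-way functions exist, then a secure generator exists.
\end{fact}

We use the tree of Goldreich, Goldwasser and Micali \cite{GGM86}. Fix a field $\F$ of constant size $2^\kappa$ and integers $\ell,L,w\ge1$. A seed $s\in\bits^\lambda$ labels the root of a binary tree of depth $\ell+\lceil\log(Lw)\rceil$. The children of a node with label $z$ are labelled by the two halves of $G(z)$. For $q\in\bits^\ell$, define:
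\begin{itemize}
    \item $s[q]$, the label of node $q$ at depth $\ell$;
    \item $s[\neg q]$, the labels of the $\ell$ siblings along the path to $q$;
    \item $R(s,q)\in\F^{L\times w}$, the matrix whose entries are the first $\kappa$ bits of the first $Lw$ leaves below $q$.
\end{itemize}
Thus $s[q]$ determines $R(s,q)$, while $q$ and $s[\neg q]$ determine $R(s,u)$ for every $u\ne q$. Each entry takes $O(\ell+\log(Lw))$ calls to $G$.

\begin{fact}[Puncturing \cite{GGM86,BW13,KPTZ13,BGI14}]\label{fact:puncture}
Let $G$ be $S$-secure and let $\ell,L,w\le S^{O(1)}$. For every $q$, the pairs $(s[\neg q],R(s,q))$ and $(s[\neg q],U)$ are $S$-indistinguishable, where $s$ and $U\in\F^{L\times w}$ are independent and uniform.
\end{fact}

Indeed, replacing the outputs of $G$ by uniform strings, first along the path to $q$ and then below $q$, shows in at most $\ell+2Lw$ steps that both pairs are pseudorandom.

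The last fact is needed only in Section~\ref{sec:three}.

\begin{fact}[Two-party DPF \cite{BGI16}]\label{fact:two}
Suppose that an $S$-secure generator exists. Let $\cV$ be a group $\F_2^v$ or $\mathbb Z_v$, let $\ell\ge1$, and suppose $\ell,\log|\cV|\le S^{O(1)}$. There is an $S$-secure $(2,1)$-DPF on $\bits^\ell$ with outputs in $\cV$, keys of $O(\lambda\ell+\log|\cV|)$ bits, and running time $\poly(\lambda,\ell,\log|\cV|)$.
\end{fact}

\section{Proof of Main Theorem}

The formal version of Theorem~\ref{thm:informal} allows outputs of $w$ bits.

\begin{theorem}\label{thm:main}
Assume that one-way functions exist, and fix constants $1\le t<p$ and $\varepsilon>0$. For $2\le N\le\lambda^{O(1)}$ and $1\le w\le\lambda^{O(1)}$, there is a secure $(p,t)$-DPF on $[N]$ with outputs in $\F_2^w$ and keys of
\[
O\!\left(\lambda N^{\frac t{p+t}}\log N+wN^{\frac t{p+t}+\varepsilon}\right)
\]
bits. Key generation takes $\poly(\lambda)$ time per key bit, and evaluation takes time $wN^{O(1)}\poly(\lambda)$.
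\end{theorem}

\paragraph{Notations}
Let $\F$ be the smallest field of characteristic two with more than $p$ elements, and write $|\F|=2^\kappa$. Let $\cE$ and $\cO$ be the sets of vectors in $\F_2^p$ of even and odd weight. Both have size $m:=2^{p-1}$. For $b\in\F_2^p$ and $I\subset[p]$, let $b_I$ be the restriction of $b$ to $I$. Hidden constants may depend on $p$ and $\varepsilon$.

\paragraph{High Level Proof Strategy}
\begin{enumerate}
    \item Section~\ref{sec:compiler} compiles a linear PIR for $X$ into a DPF on $[n]\times X$. Security has a computational part, which concerns the correction words, and an exact part, which concerns the rest of the keys.
    \item Section~\ref{sec:pir} supplies a linear PIR whose queries can be enumerated in polynomial time.
    \item Section~\ref{sec:combine} chooses $n$ and $|X|$.
\end{enumerate}

\subsection{Compilation Theorem}\label{sec:compiler}

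\begin{theorem}\label{thm:compiler}
Let $G$ be an $S$-secure generator and let $1\le t<p$. Suppose $X$ has a $t$-private $p$-server linear PIR over $\F$ with query length $\ell$ and answer length $L$. If $1\le n,w,\ell,L\le S^{O(1)}$, then there is an $S$-secure $(p,t)$-DPF on $[n]\times X$ with outputs in $\F^w$ and keys of
\[
O\!\left(4^p\,n\lambda\ell+2^p\kappa\,Lw\right)
\]
bits. Key generation runs the PIR sampler once and otherwise takes $\poly(\lambda,\log(nLw))$ time per key bit. One coordinate of an output share can be computed with $2^\ell$ evaluations of $M$ and $2^\ell L\cdot\poly(\lambda,\ell,\log(nLw))$ further time.
\end{theorem}

\subsubsection{The Construction}

A \emph{slot} is a tuple $(b,q,(s_a)_{a\in\cE})$, consisting of a pattern $b\in\F_2^p$, a query $q\in\bits^\ell$, and $m$ seeds. The \emph{packet} of party $i$ for this slot contains $b_i$. It contains $q$ if $b_i=1$. For each $a\in\cE$, it also contains the following information about $s_a$:
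\begin{equation}\label{eq:packet}
\begin{array}{c|cc}
 & a_i=0 & a_i=1\\ \hline
b_i=0 & \text{nothing} & s_a\\
b_i=1 & s_a[q] & s_a[\neg q]
\end{array}
\end{equation}
Packets are padded with zeros to a common length, which is $O(m\lambda\ell)$ bits. The \emph{mask} of the slot is
\[
\Gamma:=\sum_{a\in\cE}R(s_a,q)\in\F^{L\times w}.
\]
Given a correction word $W\in\F^{L\times w}$, define the share of party $i$ at $u\in\bits^\ell$ by
\begin{equation}\label{eq:share}
\sigma_i(u):=\sum_{a\in\cE:\,a_i=1}R(s_a,u)\;+\;b_i\cdot\ind{u=q}\cdot(W+\Gamma).
\end{equation}
Claim~\ref{cl:slot} below shows that party $i$ can compute this matrix. The DPF is Protocol~\ref{prot:dpf}. A superscript $(r,j)$ refers to slot $j$ of row $r$.

\begin{Protocol}
\textbf{Key generation}, for the point $(\rho,\alpha)\in[n]\times X$ and the value $\beta\in\F^w$.
\begin{enumerate}
    \item Run the PIR sampler on $\alpha$ to obtain $(q_i,c_i)_{i\in[p]}$.
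    \item Independently for each row $r\in[n]$, let $b^{r,1},\dots,b^{r,m}$ be a uniformly random ordering of $\cE$ if $r\ne\rho$, and of $\cO$ if $r=\rho$.
    \item If $r=\rho$ and $b^{r,j}=\e_i$, set $q^{r,j}:=q_i$. Choose all other queries $q^{r,j}$, and all seeds $s_a^{r,j}$, independently and uniformly.
    \item For $j\in[m]$, set $W_j:=C_j+\Gamma^{\rho,j}$, where
    \[
    C_j:=\begin{cases}c_i\beta^{\mathsf T}&\text{if } b^{\rho,j}=\e_i,\\ 0&\text{if $b^{\rho,j}$ is not a unit vector.}\end{cases}
    \]
    \item The key $k_i$ consists of party $i$'s packets for all $nm$ slots, and $W_1,\dots,W_m$.
\end{enumerate}
\textbf{Evaluation} at $(r,x)$. Let $\sigma_i^{r,j}$ be the share \eqref{eq:share} for slot $(r,j)$ with correction word $W_j$. Output
\[
\Eval(i,k_i,(r,x)):=\sum_{j=1}^m\ \sum_{u\in\bits^\ell}\sigma_i^{r,j}(u)^{\mathsf T}M(u,x)\in\F^w .
\]
\caption{A DPF from a linear PIR}\label{prot:dpf}
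\end{Protocol}

\subsubsection{Technical Lemmas}

The first claim describes a single slot.

\begin{claim}[Shares of a slot]\label{cl:slot}
Party $i$ can compute $\sigma_i(u)$, for every $u$, from its packet and $W$. Moreover,
\[
\sum_{i=1}^p\sigma_i(u)=\begin{cases}0&\text{if } b\in\cE,\\ \ind{u=q}\cdot(W+\Gamma)&\text{if } b\in\cO.\end{cases}
\]
\end{claim}
\begin{proof}
If $b_i=0$, the second term of \eqref{eq:share} vanishes, and the party holds $s_a$ for every $a$ in the first term. If $b_i=1$, the party knows $q$. For $u\ne q$ the second term again vanishes, and the first can be computed from the punctured keys $s_a[\neg q]$. For $u=q$, each matrix $R(s_a,q)$ with $a_i=1$ occurs once in each term. Since $\F$ has characteristic two,
\[
\sigma_i(q)=W+\sum_{a\in\cE:\,a_i=0}R(s_a,q),
\]
and the party holds $s_a[q]$ for exactly these $a$.

Now sum \eqref{eq:share} over $i$. In the first term, $R(s_a,u)$ occurs once for each $i$ with $a_i=1$, which is an even number of times. The second term is multiplied by $\sum_ib_i$, the parity of $b$.
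\end{proof}

\begin{claim}[Correctness]\label{cl:correct}
For all $(r,x)$, we have $\sum_i\Eval(i,k_i,(r,x))=\ind{(r,x)=(\rho,\alpha)}\cdot\beta$.
\end{claim}
\begin{proof}
If $r\ne\rho$, all patterns in row $r$ are even, and the sum is zero by Claim~\ref{cl:slot}. If $r=\rho$, all patterns are odd and $W_j+\Gamma^{\rho,j}=C_j$. Each unit vector occurs exactly once among the patterns. By Claim~\ref{cl:slot} and the correctness of the PIR, the sum is
\[
\sum_{j=1}^mC_j^{\mathsf T}M(q^{\rho,j},x)=\beta\sum_{i=1}^p\ip{c_i,M(q_i,x)}=\ind{x=\alpha}\cdot\beta.\qedhere
\]
\end{proof}

We turn to security. Fix a coalition $I$ with $|I|\le t$ and a party $i^*\notin I$. Let $\Pi_I$ be the list of all packets given to members of $I$. The coalition's keys are determined by $(\Pi_I,W_1,\dots,W_m)$.

\begin{claim}[Correction words are pseudorandom]\label{cl:words}
$(\Pi_I,W_1,\dots,W_m)$ is $S$-indistinguishable from $(\Pi_I,U_1,\dots,U_m)$, where the $U_j$ are uniform in $\F^{L\times w}$ and independent of each other and of $\Pi_I$.
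\end{claim}
\begin{proof}
For $0\le j\le m$, let
\[
H_j:=(\Pi_I,U_1,\dots,U_j,W_{j+1},\dots,W_m).
\]
Since $m$ is constant, it suffices to compare $H_{j-1}$ with $H_j$. Take a circuit that distinguishes them. By averaging, we can fix the output of the PIR sampler, all patterns and all queries without decreasing its advantage. Write $b=b^{\rho,j}$ and $q=q^{\rho,j}$, and put
\[
a:=b+\e_{i^*},\qquad s:=s_a^{\rho,j}.
\]
Since $b$ is odd, $a$ is even, so this seed exists. By averaging again, fix every other seed and $U_1,\dots,U_{j-1}$.

For every $i\in I$ we have $a_i=b_i$. By \eqref{eq:packet}, party $i$ receives nothing about $s$ if $b_i=0$, and receives $s[\neg q]$ if $b_i=1$. Thus $\Pi_I$ consists of constants and copies of $s[\neg q]$. The words $W_{j+1},\dots,W_m$ use the seeds of other slots, so they are constants too. Finally, $W_j=R(s,q)+C$ for a fixed matrix $C$.

Given a pair $(s[\neg q],Y)$, form $\Pi_I$, put $Y+C$ in the place of the $j$-th word, and fill in the other words. If $Y=R(s,q)$, the result is distributed as $H_{j-1}$ under our fixing. If $Y$ is independent and uniform, it is distributed as $H_j$. This map has a circuit of size $S^{O(1)}$, so the claim follows from Fact~\ref{fact:puncture}.
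\end{proof}

The coefficients $c_i$ and the value $\beta$ enter only through the correction words. It remains to show that the packets hide $\rho$ and $\alpha$.

\begin{claim}[Packets carry no information]\label{cl:packets}
The distribution of $\Pi_I$ does not depend on $(\rho,\alpha,\beta)$.
\end{claim}
\begin{proof}
Define the \emph{trace} of a slot to be $(b_I,q)$ if $b_I\ne0$, and $(0,\bot)$ if $b_I=0$. The coalition's packets for a slot are a fixed function of its trace and its seeds. The seeds are uniform and independent of all traces. It is therefore enough to show that the joint distribution of the traces does not depend on $(\rho,\alpha,\beta)$.

Every vector in $\F_2^I$ has exactly $2^{p-1-|I|}$ extensions in $\cE$, and the same number in $\cO$, because coordinate $i^*$ can be used to fix the parity. Hence in every row, including row $\rho$, the sequence $b_I^{r,1},\dots,b_I^{r,m}$ is a uniformly random ordering of the same multiset. These orderings are independent across rows.

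Now condition on all the full patterns. They are independent of the PIR sampler. The query $q_i$ is used only in the slot with pattern $\e_i$, so it appears in one trace if $i\in I$ and in no trace otherwise. By privacy of the PIR, the queries $(q_i)_{i\in I}$ are independent and uniform. Every other query that appears in a trace is fresh. So, whatever the patterns are, all queries that appear in traces are independent and uniform.

This describes the distribution of the traces without reference to $(\rho,\alpha,\beta)$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:compiler}}

\begin{proof}
Claims~\ref{cl:slot} and~\ref{cl:correct} show that Protocol~\ref{prot:dpf} is well defined and correct. By Claim~\ref{cl:words}, the view of a coalition is $S$-indistinguishable from $(\Pi_I,U_1,\dots,U_m)$. By Claim~\ref{cl:packets}, the latter distribution does not depend on the point or its value. This proves security.

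A key has $nm$ packets of $O(m\lambda\ell)$ bits and $m$ words of $\kappa Lw$ bits, which gives the stated length. Key generation follows one path of length $\ell$ in each of $nm^2$ trees, and expands $m^2$ matrices in the special row. This takes $O(n\ell+Lw)$ calls to $G$. For one output coordinate, a party enumerates $u\in\bits^\ell$ and computes $M(u,x)$ and one column of each of the $m$ matrices $\sigma_i^{r,j}(u)$. Each such column involves at most $mL$ tree leaves.
\end{proof}

\subsection{Linear PIR with Logarithmic Queries}\label{sec:pir}

The parameters in the next lemma are due to Beimel, Ishai and Kushilevitz \cite{BIK05}. We include a proof because we need the exact form of Definition~\ref{def:pir}. It follows the method of Woodruff and Yekhanin \cite{WY07}, which interpolates along a random curve using derivatives.

\begin{lemma}\label{lem:pir}
For all constants $1\le t<p$ and $\varepsilon>0$, there is a constant $C\ge1$ with the following property. For every $Z\ge2$, the set $[Z]$ has a $t$-private $p$-server linear PIR over $\F$ with
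\[
2^\ell=O(Z^C)\qquad\text{and}\qquad L=O(Z^{t/p+\varepsilon}).
\]
The sampler and the map $M$ can be computed in time $L\cdot\poly(\log Z)$.
\end{lemma}
\begin{proof}
Let $K\ge2$ be the least integer with $K^\varepsilon\ge3$, and set
\[
d:=\lceil\log_KZ\rceil,\qquad h:=Kd,\qquad\nu:=\lfloor dt/p\rfloor .
\]
Split $[h]$ into $d$ blocks of size $K$. Identify each $x\in[Z]$ with a distinct $d$-element subset of $[h]$, by letting the base-$K$ digits of $x-1$ select one element from each block.

A query is a vector $q\in\F^h$, so $\ell=\kappa h$. The coordinates of an answer are indexed by the sets $T\subset[h]$ with $|T|\le\nu$. Define
\[
M(q,x)_T:=\ind{T\subseteq x}\prod_{j\in x\setminus T}q_j .
\]
Fix distinct nonzero elements $\xi_1,\dots,\xi_p\in\F$. On input $\alpha$, the sampler chooses independent uniform $v_1,\dots,v_t\in\F^h$ and sets
\[
z(Y):=\mathbf 1_\alpha+v_1Y+\dots+v_tY^t,\qquad q_i:=z(\xi_i),
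\]
where $\mathbf 1_\alpha\in\F^h$ is the indicator vector of the set $\alpha$. For any $t$ indices $i$, the matrix $(\xi_i^k)_{i,\,1\le k\le t}$ is invertible. Hence any $t$ queries are independent and uniform.

Next we define the coefficients. By the Chinese remainder theorem, a polynomial of degree less than $p(\nu+1)$ is a linear function of its residues modulo $(Y-\xi_i)^{\nu+1}$, for $i\in[p]$. So there are linear functionals $\varphi_i:\F[Y]\to\F$ such that $\varphi_i$ vanishes on the multiples of $(Y-\xi_i)^{\nu+1}$, and
\begin{equation}\label{eq:hermite}
P(0)=\sum_{i=1}^p\varphi_i(P)\qquad\text{whenever }\deg P<p(\nu+1).
\end{equation}
The sampler outputs
\[
c_{i,T}:=\varphi_i\Big(\prod_{j\in T}\big(z_j(Y)-q_{i,j}\big)\Big).
\]

To check correctness, let $P_x(Y):=\prod_{j\in x}z_j(Y)$. Its degree is at most $dt<p(\nu+1)$. Since $|x|=|\alpha|$, we have $P_x(0)=\ind{x=\alpha}$. For each $i$, write $z_j=q_{i,j}+(z_j-q_{i,j})$ and expand:
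\[
P_x(Y)=\sum_{T\subseteq x}\ \prod_{j\in x\setminus T}q_{i,j}\ \prod_{j\in T}\big(z_j(Y)-q_{i,j}\big).
\]
The last product is divisible by $(Y-\xi_i)^{|T|}$, so $\varphi_i$ vanishes on every term with $|T|>\nu$. Therefore $\varphi_i(P_x)=\ip{M(q_i,x),c_i}$, and \eqref{eq:hermite} gives correctness.

For the lengths, note that $K^d\le KZ$. We have
\[
L=\sum_{k\le\nu}\binom{Kd}{k}\le K^\nu\sum_{k=0}^{Kd}\binom{Kd}{k}K^{-k}
=K^\nu\Big(1+\frac1K\Big)^{Kd}\le K^{dt/p}\,3^d\le(KZ)^{t/p+\varepsilon}.
\]
Also $2^\ell=2^{\kappa Kd}\le(KZ)^C$ for $C:=\kappa K/\log K$. Each coordinate of $M(q,x)$ and of $c_i$ takes $\poly(h)$ field operations, and $h=O(\log Z)$.
\end{proof}

\subsection{Combining the Two}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the generator of Fact~\ref{fact:hill}, with $S=\lambda$. Set
\[
n:=\big\lceil N^{\frac t{p+t}}\big\rceil,\qquad Z:=\big\lceil N^{\frac p{p+t}}\big\rceil,
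\]
and identify $[N]$ with a subset of $[n]\times[Z]$. Lemma~\ref{lem:pir} gives a linear PIR for $[Z]$ with $\ell=O(\log N)$ and $L=O(N^{t/(p+t)+\varepsilon})$. All parameters are polynomial in $\lambda$, so Theorem~\ref{thm:compiler} gives a secure $(p,t)$-DPF with keys of
\[
O(n\lambda\ell+Lw)=O\!\left(\lambda N^{\frac t{p+t}}\log N+wN^{\frac t{p+t}+\varepsilon}\right)
\]
bits. The running times follow from the same two statements, since $2^\ell L=N^{O(1)}$. Finally, project the outputs from $\F^w$ to $\F_2^w$.
\end{proof}

\section{Applications}

We give two consequences of the compiler. The first reduces the evaluation time, and the second goes beyond point functions.

\subsection{Fast Evaluation Below the Square Root}

The large running time in Theorem~\ref{thm:main} is needed only to approach the exponent $t/(p+t)$. To get below $1/2$, it is enough to apply the PIR to a small part of the address.

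\begin{theorem}\label{thm:fast}
Assume that one-way functions exist, and fix $1\le t<p$. There is a constant $c>0$ such that the following holds for every constant $0<\tau\le1$. For $2\le N\le\lambda^{O(1)}$, there is a secure $(p,t)$-DPF on $[N]$ with outputs in $\F_2$, keys of $O(\lambda N^{1/2-c\tau}\log N)$ bits, and evaluation time $N^\tau\poly(\lambda)$.
\end{theorem}
\begin{proof}
Let $\theta:=(1+t/p)/2<1$, and let $C$ be the constant of Lemma~\ref{lem:pir} for $\varepsilon=\theta-t/p$. Put $\eta:=\tau/(C+1)\le1/2$ and
\[
Z:=\lceil N^\eta\rceil,\qquad
n:=\big\lceil N^{(1-(1-\theta)\eta)/2}\big\rceil,\qquad
w:=\big\lceil N^{(1-(1+\theta)\eta)/2}\big\rceil .
\]
The three exponents sum to one, so $[N]$ embeds in $[n]\times[Z]\times[w]$. To share the bit $\beta$ at $(\rho,\alpha,\gamma)$, use Theorem~\ref{thm:compiler} to share the vector $\beta\e_\gamma$ at $(\rho,\alpha)$. To evaluate at $(r,x,y)$, compute only coordinate $y$ of the share at $(r,x)$, and project it to $\F_2$.

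Here $\ell=O(\log N)$ and $Lw=O(Z^\theta w)=O(n)$. The key therefore has $O(n\lambda\log N)$ bits, which is the stated bound for $c:=(1-\theta)/(2C+2)$. The evaluation time is $2^\ell L\cdot\poly(\lambda)$, and $2^\ell L=O(Z^{C+1})=O(N^\tau)$.
\end{proof}

\subsection{Sharing a Function from Any Small Family}

A standard reduction \cite{GI14,BGI15} extends the main theorem to any family with $N$ members.

\begin{corollary}
Under the assumptions of Theorem~\ref{thm:main}, let $g_1,\dots,g_N$ be public Boolean functions on a common domain. A secret member $g_\alpha$ can be split into $p$ keys of $O(\lambda N^{t/(p+t)+\varepsilon})$ bits, any $t$ of which hide $\alpha$. On any input $y$, the parties can locally compute XOR-shares of $g_\alpha(y)$, using $\poly(\lambda,N)$ time and one evaluation of each $g_x$.
\end{corollary}
\begin{proof}
Share the value $1$ at $\alpha$. Party $i$ outputs $\sum_x\Eval(i,k_i,x)\,g_x(y)$ over $\F_2$. These outputs sum to $g_\alpha(y)$.
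\end{proof}

Taking $g_x(y)=\ind{y<x}$ gives distributed comparison functions with this key length. Taking $y$ to be an $N$-bit database and $g_x(y)=y_x$ gives a computationally $t$-private PIR with this upload, in which each server replies with one bit.

\section{Shorter Keys for Three Parties}\label{sec:three}

For three parties the exponent can be made arbitrarily small if evaluation may take superpolynomial time. Security should then hold against adversaries that run for at least as long as the honest parties, so we assume a correspondingly stronger generator. We say that a generator or a DPF is \emph{quasi-polynomially secure} if it is $2^{(\log\lambda)^c}$-secure for every constant $c\ge1$.

\begin{theorem}\label{thm:three}
There are $(3,2)$-DPFs on $[N]$ with outputs in $\F_2$ and the following parameters.
\begin{enumerate}
    \item Assume a quasi-polynomially secure generator. For every constant $\varepsilon>0$ and $N\le\lambda^{O(1)}$, the keys have $O(\lambda(\log N)^{O(1)}+N^\varepsilon)$ bits, evaluation takes time $2^{(\log N)^{O(1)}}\poly(\lambda)$, and the DPF is quasi-polynomially secure.
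    \item Assume an $S$-secure generator for $S=2^{\lambda^\gamma}$, where $\gamma>0$ is a constant. For a suitable $\lambda=N^{o(1)}$, the keys have $2^{O(\sqrt{\log N}\log\log N)}$ bits, evaluation takes time $S^{O(1)}$, and the DPF is $S$-secure.
\end{enumerate}
\end{theorem}

The proof has two steps.
\begin{enumerate}
    \item Each pair of parties emulates one server of a perfectly secure $(3,1)$-DPF. A coalition of two parties then controls only one server (Lemma~\ref{lem:emulate}).
    \item The emulation enumerates the part of a server's key on which evaluation is not linear. We give a $(3,1)$-DPF in which this part is short (Lemma~\ref{lem:mv}).
\end{enumerate}
In this section, parties and servers are numbered $0,1,2$.

\subsection{Emulating Servers by Pairs}

Say that a DPF has \emph{type $(\cU,\cV)$} if each key is a pair $(u,y)\in\cU\times\cV$, where $\cV$ is a group as in Fact~\ref{fact:two}, and $y\mapsto\Eval(j,(u,y),x)$ is a group homomorphism for all $j,u,x$. The next lemma is an instance of player emulation \cite{HM00}.

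\begin{lemma}\label{lem:emulate}
Suppose that an $S$-secure generator exists. Given a perfectly secure $(3,1)$-DPF of type $(\cU,\cV)$ with $1\le\log|\cU|,\log|\cV|\le S^{O(1)}$, there is an $S$-secure $(3,2)$-DPF with the same domain and outputs, whose keys have $O(\lambda\log|\cU|+\log|\cV|)$ bits. Its evaluation makes $2|\cU|$ calls to the given evaluation algorithm and takes $|\cU|\cdot\poly(\lambda,\log|\cU|,\log|\cV|)$ further time.
\end{lemma}
\begin{proof}
The dealer samples keys $(u_j,y_j)$, for $j=0,1,2$, of the given DPF. For each $j$, it uses Fact~\ref{fact:two}, with fresh randomness, to share the value $y_j$ at the point $u_j\in\cU$ between the two parties other than $j$. Let $y_{j,i}(u)\in\cV$ be party $i$'s share at $u$ in instance $j$. On input $x$, party $i$ outputs
\[
\sum_{j\ne i}\ \sum_{u\in\cU}\Eval\big(j,(u,y_{j,i}(u)),x\big).
\]
The two shares at $u$ in instance $j$ sum to $\ind{u=u_j}\cdot y_j$. By the homomorphism property, the three outputs sum to $\sum_j\Eval(j,(u_j,y_j),x)$, which is the correct value.

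Consider the coalition that misses party $i^*$. It holds both keys of instance $i^*$, and exactly one key of each other instance. Condition on the three server keys. By Fact~\ref{fact:two}, we can replace the two single keys, one after the other, by samples from distributions that do not depend on any server key. The resulting view is a randomized function of $(u_{i^*},y_{i^*})$ alone. By perfect security, its distribution does not depend on the shared point or value. Smaller coalitions see part of such a view.
\end{proof}

\subsection{A Three-Server DPF with a Short Nonlinear Part}

The construction below is a variant of matching-vector PIR \cite{Efr12,DG16}, which also underlies the DPFs of \cite{BGIK22a}. It uses the polynomials of Barrington, Beigel and Rudich \cite{BBR94}, with unequal degrees in the two characteristics.

\begin{fact}[\cite{BBR94}]\label{fact:bbr}
Let $A$ be a power of a prime $\pi$, and let $\alpha\in\bits^d$. Write $\Delta(x)$ for the Hamming distance from $x$ to $\alpha$. There is a multilinear polynomial over $\F_\pi$ of degree less than $A$ that equals $\ind{A\text{ divides }\Delta(x)}$ on $\bits^d$.
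\end{fact}
\begin{proof}
Take $\sum_{k<A}(-1)^k\binom{\Delta(x)}k$. The binomial coefficient is the $k$-th elementary symmetric polynomial in the bits $x_j\oplus\alpha_j$, each of which is $x_j$ or $1-x_j$. This gives the degree bound. The sum is the coefficient of $Y^{A-1}$ in $(1-Y)^{\Delta(x)-1}$, computed in $\F_\pi[Y]/(Y^A)$. In this ring $(1-Y)^A=1$, so the exponent can be reduced modulo $A$. The coefficient is then zero unless the reduced exponent is $A-1$, in which case it is $(-1)^{A-1}=1$ in $\F_\pi$.
\end{proof}

\begin{lemma}\label{lem:mv}
Let $A$ be a power of $3$ and $B$ a power of $2$, with $AB>d$. Let $\cU$ be the space of multilinear polynomials in $d$ variables of degree less than $A$ over $\F_3$. Let $\cV$ be the space of those of degree less than $B$ over $\F_4$. There is a perfectly secure $(3,1)$-DPF of type $(\cU,\cV)$ on $\bits^d$ with outputs in $\F_4$.
\end{lemma}
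\begin{proof}
Let $\omega\in\F_4$ have order three. Since the characteristic is two, $\sum_{j=0}^2\omega^{jk}=\ind{k=0}$ for $k\in\F_3$. By Fact~\ref{fact:bbr}, there are $\Phi\in\cU$ and $\Psi\in\cV$ such that, on $\bits^d$,
\[
\Phi(x)=1-\ind{A\text{ divides }\Delta(x)},\qquad\Psi(x)=\ind{B\text{ divides }\Delta(x)}.
\]
The dealer chooses independent uniform $P\in\cU$ and $Q\in\cV$, and gives server $j$ the key
\[
u_j:=P+j\Phi,\qquad y_j:=\omega^{-P(\alpha)}\beta\,\Psi+\omega^jQ .
\]
Here $u_j$ is uniform, and $y_j$ is uniform given $P$. So each key is uniform in $\cU\times\cV$.

Define $\Eval(j,(u,y),x):=\omega^{u(x)}y(x)$, which is additive in $y$. The three outputs sum to
\[
\omega^{P(x)-P(\alpha)}\beta\,\Psi(x)\sum_{j=0}^2\omega^{j\Phi(x)}
\;+\;\omega^{P(x)}Q(x)\sum_{j=0}^2\omega^{j(\Phi(x)+1)} .
\]
Since $\Phi(x)\in\{0,1\}$, we have $\Phi(x)+1\ne0$ in $\F_3$, and the second term vanishes. The first term vanishes unless both $A$ and $B$ divide $\Delta(x)$. As $\Delta(x)\le d<AB$, this happens only at $x=\alpha$, where the term equals $\beta$.
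\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

\begin{proof}
Let $d:=\lceil\log N\rceil$. Apply Lemma~\ref{lem:emulate} to Lemma~\ref{lem:mv}, and project the outputs to $\F_2$. It remains to choose $A$ and $B$. In both parts we use $\dim\cU\le(d+1)^A$.

For the first part, we may assume $\varepsilon\le1$. Choose a constant power $A\ge9$ of $3$ such that $H(2/A)\le\varepsilon$, where $H$ is the binary entropy function. We may assume $d\ge A$. Let $B$ be the least power of $2$ with $AB>d$, so that $B\le2d/A$. Then $\log|\cU|=(\log N)^{O(1)}$, and
\[
\dim\cV=\sum_{k<B}\binom dk\le2^{H(2/A)d}\le2N^\varepsilon .
\]
Lemma~\ref{lem:emulate} gives the stated key length, running time and security.

For the second part, choose $A\in(\sqrt d,3\sqrt d]$ and $B\in(\sqrt d,2\sqrt d]$. Both dimensions are then at most $D:=(d+1)^{3\sqrt d}$. Take $\lambda:=\lceil D^{1/\gamma}\rceil$, so that $S\ge2^D$. The keys have $O(\lambda D)=2^{O(\sqrt{\log N}\log\log N)}$ bits, and evaluation takes time $3^D\poly(\lambda,D)=S^{O(1)}$.
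\end{proof}

\begin{remark}
Any DPF with $\mu$-bit keys and outputs in a prime field $\F_\pi$ can be given type $(\bits^\mu,\F_\pi)$: multiply its output by $y$, and always issue $y=1$. Theorem~27 of \cite{PSM26} gives, for every power of two $N$, a perfectly secure $(3,1)$-DPF on $[N]$ with $\mu=2^{O((\log\log N)^2)}$, over a prime field that depends on $N$. The three keys determine the shared value, so $\log\pi\le3\mu$. Under the assumption of the second part of Theorem~\ref{thm:three}, Lemma~\ref{lem:emulate} with $\lambda=\mu^{O(1)}$ therefore gives a $(3,2)$-DPF over that field with keys of $2^{O((\log\log N)^2)}$ bits. Its evaluation enumerates all $2^\mu$ server keys.
\end{remark}

\newpage
\end{document}
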